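\documentclass[english,leqno]{article}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mdframed}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\est}{\tilde d}

\begin{document}
\title{\Large Exact Distance Oracles for Minor-Free Graphs in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\small
Multiple-source shortest path data structures report exact distances in a planar graph when one endpoint lies on a prescribed face. The restriction to a face was recently lifted by Mozes and Prigan, at a cost of $n^{o(1)}$ in the preprocessing time. We lift the restriction to planar graphs. For every fixed $h$, an undirected weighted $K_h$-minor-free graph on $n$ vertices can be preprocessed in $n^{1+o(1)}$ time so that the exact distance between any two vertices can be reported in $n^{o(1)}$ time. The published exact oracles with comparable query time for these graphs use space $n^{2-1/\Theta(h)}$.

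The result follows from an almost-linear time reduction to planar graphs that preserves all distances exactly. Its main part eliminates the vortices of the Graph Minor Structure Theorem, using Single-Source Shortest Path computations and queries to planar oracles.
\end{abstract}

\section{Introduction}

An \emph{exact distance oracle} for a weighted graph $G$ is a data structure that returns $d_G(u,v)$ when given two vertices $u,v$. Ideally, its \emph{preprocessing time} and \emph{space} are close to linear and its \emph{query time} is close to constant. Planar graphs are now known to admit such oracles. We show that the same is true of every proper minor-closed class of undirected graphs.

\paragraph{Previous Work.} In the Multiple-Source Shortest Paths (MSSP) problem, $G$ is planar and $u$ lies on a given face $f$. Klein \cite{Klein} solved it with $O(n\log n)$ preprocessing and $O(\log n)$ query time. Das, Kipouridis, Probst Gutenberg and Wulff-Nilsen \cite{DKPW} gave a divide-and-conquer algorithm that replaces $\log n$ by $\log|f|$, and Cabello, Chambers and Erickson \cite{CCE} treated a face of a surface-embedded graph. MSSP is the basis of the planar oracles with almost-linear space of Charalampopoulos et al.\ \cite{CGL}. Mozes and Prigan \cite{MP} showed how to construct such oracles in $n^{1+o(1)}$ time.

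These results rely on the fact that two paths which cross must share a vertex. This fails in $K_h$-minor-free graphs, where much less is known:
\begin{itemize}
\item \underline{Exact Oracles:} Recursive separators give space $\tilde O(n^{3/2})$ and query time $\tilde O(\sqrt n)$. Polylogarithmic query time was obtained through VC-dimension by Le and Wulff-Nilsen \cite{LW} for unweighted graphs, and by Karczmarz and Zheng \cite{KZ} for weighted graphs. Both results allow directed edges, and both use space $n^{2-1/\Theta(h)}$.
\item \underline{Approximate Oracles:} Abraham and Gavoille \cite{AG} gave $(1+\epsilon)$-approximate oracles of near-linear size for undirected graphs. Even with approximation, near-linear preprocessing time is a very recent result \cite{SPD}.
\end{itemize}

\paragraph{The Structure Theorem.} Robertson and Seymour \cite{RS} proved that minor-free graphs are assembled, by clique-sums, from surface-embedded graphs with a few apices and \emph{vortices}. Hajiaghayi and JafariRaviz \cite{HJ} recently showed how to compute this decomposition in almost-linear time. For distances in undirected graphs, the clique-sums, apices and handles yield to standard methods. The difficulty lies with the vortices. A vortex is a non-planar graph of bounded pathwidth attached along a face. It may contain $\Omega(n)$ crossings, and a single shortest path may enter and leave it $\Omega(n)$ times.

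\paragraph{Our Contribution.} We prove the following.

\begin{theorem}\label{thm:main}
Fix $h$. Given an undirected $n$-vertex $K_h$-minor-free graph with non-negative edge weights, a randomized algorithm builds in $n^{1+o(1)}$ time and space an oracle with query time $n^{o(1)}$. With high probability, the oracle returns the exact distance for all pairs of vertices.
\end{theorem}

All three bounds are optimal up to $n^{o(1)}$ factors. The theorem and its proof provide:
\begin{itemize}
\item \underline{MSSP Without a Face:} The distances among any $k$ vertices can be computed in time $(n+k^2)n^{o(1)}$. In particular, the dense distance graph of a minor-free graph with $O(\sqrt n)$ boundary vertices takes almost-linear time. Running one shortest path computation per boundary vertex takes about $n^{3/2}$.
\item \underline{A Reduction to Planar Graphs:} We compute a planar graph of size $n^{1+o(1)}$ and attach each vertex of $G$ to $n^{o(1)}$ of its vertices, so that $d_G(u,v)$ is the length of the shortest route from an attachment of $u$ to an attachment of $v$.
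\end{itemize}
Unlike \cite{MP,LW,KZ}, we do not handle directed graphs, and our query time is subpolynomial but not polylogarithmic. We repeatedly use that two undirected shortest paths meet in a single subpath.

Several ingredients are borrowed. Recursive separation by paths of one shortest path tree goes back to Lipton and Tarjan \cite{LT} and Thorup \cite{Thorup}. Shortest paths that run through vortices were used as separators in \cite{AG}. We remove handles by a tree-cotree decomposition \cite{Eppstein}, and glue copies of the resulting disc as Kutz does \cite{Kutz}. Confining a shortest path between the shortest paths to two extreme boundary vertices is the idea behind \cite{DKPW}. Our additions are Lemma~\ref{lem:hubs}, which finds few vertices that hit every shortest path visiting many parts of a vortex, and Lemma~\ref{lem:anchor}, which makes the confinement argument work although paths can cross inside the vortex.

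\section{Preliminaries}\label{sec:prelim}

All graphs are undirected. The weight of an edge $e$ is $\ell(e)$, the size $|H|$ of a graph counts its vertices and edges, and $P[a,b]$ is the subpath of $P$ between $a$ and $b$. Weights are non-negative integers that fit in $O(1)$ words. Integrality is used only to break ties, which for real weights can be done symbolically. Hidden constants depend on $h$.

\begin{theorem}[\cite{MP}]\label{thm:planar}
A weighted planar graph of size $m$ can be preprocessed in $m^{1+o(1)}$ time and space so that exact distance queries take $\log^{2+o(1)}m$ time.
\end{theorem}

\paragraph{Sketches.} A \emph{sketch} of $G$ consists of a weighted planar graph $R$, a map $\varphi:V(R)\to V(G)$, and for each $u\in V(G)$ a list of \emph{anchors} $(a,\delta)$ with $a\in V(R)$. We require $\ell(ab)\ge d_G(\varphi(a),\varphi(b))$ for each edge $ab$ of $R$, and $\delta\ge d_G(u,\varphi(a))$ for each anchor $(a,\delta)$ of $u$. The \emph{estimate}
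\[
\est(u,v)=\min\{\delta+d_R(a,a')+\delta' : (a,\delta)\text{ is an anchor of }u,\ (a',\delta')\text{ is an anchor of }v\}
\]
is then at least $d_G(u,v)$. The sketch is \emph{exact} for $u,v$ if equality holds.

Sketches are combined by taking disjoint unions, and a sketch of a subgraph is a sketch of $G$. To \emph{register} a vertex $z$ in a subgraph $G'$, we add an isolated copy of $z$ to $R$ and give each $u\in V(G')$ the anchor $(z,d_{G'}(u,z))$. This takes one Single-Source Shortest Paths (SSSP) computation. It makes the sketch exact for all pairs with a shortest path that lies in $G'$ and contains $z$.

\paragraph{Vortex Graphs.} Let $\Delta$ be a closed disc. A \emph{vortex graph of width $w$} has \emph{flat} vertices and \emph{vortex} vertices, arranged as follows.
\begin{itemize}
\item Each vortex vertex $x$ has a closed interval $I(x)$ of the circle $\partial\Delta$. Adjacent vortex vertices have intersecting intervals. For each $t\in\partial\Delta$, the \emph{bag} $B(t)=\{x:t\in I(x)\}$ has at most $w$ elements.
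\item The flat vertices and the edges between them are drawn in the interior of $\Delta$. An edge between a flat vertex $p$ and a vortex vertex $x$ is called a \emph{stem}. It is drawn from $p$ to a point of $I(x)$, its \emph{foot}. The drawing has no crossings and the feet are distinct.
\end{itemize}
Edges between vortex vertices are not drawn. Subgraphs of vortex graphs are vortex graphs. A \emph{crosscut} is a simple curve in $\Delta$ that meets $\partial\Delta$ exactly in its two ends. A vortex vertex whose interval contains neither end is said to lie on the side of the crosscut that contains its interval.

\begin{claim}\label{clm:cut}
Let $\gamma$ be a crosscut with ends $s,t$, and let $Y$ be a set of flat vertices such that $\gamma$ meets the drawing only in $Y$ and in edges incident to $Y$. Then a path avoiding $Y\cup B(s)\cup B(t)$ stays on one side of $\gamma$.
\end{claim}
\begin{proof}
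Each edge of the path is either drawn disjointly from $\gamma$, or joins two intersecting intervals that avoid $s$ and $t$.
\end{proof}

\paragraph{Simplifying assumptions.} In Sections \ref{sec:overview}--\ref{sec:analysis}, the input is a connected vortex graph $H$ of size $n$ and constant width $w$, with at least one vortex vertex. We write $d=d_H$. Each vortex vertex $x$ has a flat neighbor $\hat x$ of degree one. Weights are positive and shortest paths in $H$ are unique. We call these paths \emph{geodesics}. The goal is a sketch that is exact for all pairs of flat vertices. Appendix~\ref{app} reduces Theorem~\ref{thm:main} to this setting.

\begin{claim}\label{clm:meet}
Let $P$ be a geodesic contained in a subgraph $H'$, and let $Q$ be a shortest path of $H'$. Then $P\cap Q$ is empty or a common subpath.
\end{claim}
\begin{proof}
If $a,b$ lie on both paths, then $Q[a,b]$ is no longer than the geodesic $P[a,b]$, so the two coincide.
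\end{proof}

\section{High-Level Overview}\label{sec:overview}

\paragraph{Preprocessing.} We separate $H$ recursively by a few bags and a few geodesics made of flat vertices, which we call \emph{rays}. Paths through the bags are handled by registering their vertices. A geodesic that meets a ray $Q$ consists of a path from $u$ to $Q$, a subpath of $Q$, and a path from $Q$ to $v$. We treat the first and the last part separately, in two planar graphs glued along $Q$.

So let $P$ be a geodesic from $u$ to $Q$. After its last visit to the vortex, $P$ runs in the plane. We would like to skip everything up to that visit with a single anchor. The anchor will be a \emph{star}: a new vertex that replaces the vortex along an interval $A$ of $\partial\Delta$. It represents one vortex vertex $z$, and each stem in $A$ is redirected to it and lengthened by the distance to $z$. Stars on disjoint intervals can be drawn without crossings. A star serves $P$ if $P$ passes through $z$ and later leaves the vortex for good within $A$. Two things have to be arranged.

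First, each interval should need only few choices of $z$. We organize $\partial\Delta$ into a tree of intervals, the \emph{blocks}, of depth $O(\sqrt{\log n})$ and degree $2^{O(\sqrt{\log n})}$. Each block gets $n^{o(1)}$ \emph{hubs}, so that a geodesic avoiding the hubs visits only $O(\log n)$ children of the block. To find hubs, we compute a shortest path between two parts of the vortex. If it fails to supply a hub for $P$, then it must run through the vortex underneath many of the places where $P$ enters or leaves. Deleting it makes the vortex thinner at those places, which can happen only $w$ times.

Second, $u$ must find its star without knowing where $P$ ends. Follow the blocks that contain the last visit of $P$, from the root down to the first block $A$ for which $P$ passes a hub. Above $A$, the path visits few children of each block. We can therefore guess, among $n^{o(1)}$ options that do not depend on $u$, a set of blocks that includes $A$ and no other block visited by $P$. We replace these blocks by stars. The star of $A$ and the final part of $P$ now form a barrier that no path can cross without touching it. A shortest path from $u$ to one of two fixed extreme targets must touch the barrier, and hence must agree with $P$ up to the star. Two SSSP computations per guess thus reveal the right star for all vertices $u$ at once.

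The weights of star edges are themselves distances in $H$. We build the sketch bottom-up, and read these weights off the part already built.

\paragraph{Handling a query.} We query a planar oracle for each pair consisting of an anchor of $u$ and an anchor of $v$, and return $\est(u,v)$.

\section{The Data Structure}\label{sec:ds}

\paragraph{The Separator Tree.} Let $T$ be the shortest path tree of $H$ from some vortex vertex. The \emph{ray} of a flat vertex $v$ is the path that follows $T$ from $v$ towards the root and stops just before the first vortex vertex. The next edge of $T$ is a stem. We call it and its foot the stem and the foot of the ray.

Collapse $\partial\Delta$ to one vertex. The drawing becomes a graph on the sphere, and the parent edges of the flat vertices form a spanning tree of it. Add dummy edges, allowing loops and parallel edges, until every face has at most three sides. Dummy edges are used only in this paragraph, and their ends on $\partial\Delta$ are also called feet. The edges outside the spanning tree form a spanning tree of the dual with maximum degree three. Split this dual tree recursively at edges that leave a constant fraction of the faces on each side. This gives a binary tree of depth $O(\log n)$ whose leaves are single faces. Each node has at most three \emph{rays} and three \emph{feet}:
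\begin{itemize}
\item A node that is split at an edge $e$ has the rays of the flat ends of $e$. Its feet are the feet of these rays and the feet of $e$, if any. The \emph{curve} of the node is the fundamental cycle of $e$. In $\Delta$, this is either a closed curve in the interior, or a crosscut between two feet of the node.
\item A leaf has the rays of the flat corners of its face, and their feet.
\end{itemize}
The \emph{bags} of a node are the bags at its feet. We identify each node with a vertex set $K$, starting with $V(H)$ at the root. The separator $S(K)$ consists of the vertices of $K$ in the rays and bags of the node. Each child receives the vertices of $K\setminus S(K)$ on its side of the curve. (If the curve is closed, all vortex vertices lie outside it.)

\paragraph{Hubs.} Let $H'$ be a subgraph of $H$, and let $F\subseteq\partial\Delta$ be a finite set of points whose bags contain no vertex of $H'$. The components of $\partial\Delta\setminus F$ are called \emph{cells}. The interval of each vortex vertex of $H'$ lies in one cell, and a path containing that vertex \emph{visits} the cell.

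A \emph{flight} of a path is a subpath that joins two vortex vertices and has at least one inner vertex, all inner vertices being flat. It is drawn as a crosscut. It is \emph{long} if its feet lie in different cells. The flights of one path are disjoint crosscuts, so those that join two given cells are parallel. We call the first and the last of these \emph{outermost}.

\begin{mdframed}
\textbf{Procedure} \textsc{Hubs}$(H',F,j)$
\begin{enumerate}
\item Set $Z\gets\emptyset$. If $j=0$, return $Z$.
\item For each pair of distinct cells whose vortex vertices are joined by a path in $H'$:
\begin{enumerate}
\item Compute a shortest such path $Q$.
\item For each foot $t$ of each outermost long flight of $Q$, add $B(t)\cap V(H')$ to $Z$.
\item Add \textsc{Hubs}$(H'-V(Q),F,j-1)$ to $Z$.
\end{enumerate}
\item Return $Z$.
\end{enumerate}
\end{mdframed}

\paragraph{The Block Tree.} Let $b=\lceil\sqrt{\log_2 n}\rceil$. For a node $K$ whose depth is a multiple of $b$, let $F_K$ consist of the feet of $K$ and of its descendants fewer than $b$ levels below it. Thus $|F_K|\le 3\cdot 2^b$. Let $X_K$ be the set of vertices of $K$ in the bags at $F_K$, and put
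\[
Z_K=X_K\cup\textsc{Hubs}(H[K\setminus X_K],F_K,w).
\]
A \emph{block} is a connected subset of $\partial\Delta$, and a vortex vertex $x$ \emph{belongs} to a block $A$ if $I(x)\subseteq A$. Each block of level $j$ has a node of depth $jb$ that contains all vertices belonging to it. The block of level $0$ is $\partial\Delta$, and its node is the root. The children of a block $A$ with node $K$ are those components of $A\setminus F_K$ to which some vertex belongs. They are numbered $1,2,\dots$. The vertices belonging to one child avoid all bags of these $b$ levels and lie on the same side of each of their curves. So they lie in a common node $b$ levels below $K$, which is the node of the child.

The block tree has depth $O(\sqrt{\log n})$, and blocks of the same level are disjoint. The \emph{hubs} of a block with node $K$ are the elements of $Z_K$, in some fixed order.

\paragraph{Stars.} Let $K$ be any node of the separator tree, and let $K^\circ$ be $K$ without the vertices in its bags. Let $\est$ denote the estimate of the sketch built so far. For distinct vortex vertices $x,z$ put
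\[
\lambda(x,z)=\est(\hat x,\hat z)-\ell(x\hat x)-\ell(z\hat z),
\]
and put $\lambda(x,x)=0$. Always $\lambda(x,z)\ge d(x,z)$.

Let $z$ be the $i$th hub of a block $A$. To \emph{star $A$ with index $i$} in $H[K^\circ]$, we replace all vertices belonging to $A$ by one new vertex $s_A$, with $\varphi(s_A)=z$. Each stem $px$ at a replaced vertex $x$ becomes an edge $ps_A$ of weight $\ell(px)+\lambda(x,z)$, or is dropped if this is infinite. All other edges at replaced vertices are dropped. If $A$ has fewer than $i$ hubs, we just delete its vertices.

\paragraph{Plans.} A \emph{plan} $\pi$ consists of a level $j$, an index $i$, a bit, and a prime $p_k$ and a residue $a_k$ modulo $p_k$ for each $0\le k<j$. The pair $(j,i)$ is its \emph{type}. The primes are among the first $\Lambda(b+2)+1$ primes, where $\Lambda=O(\log n)$ is given by Lemma~\ref{lem:blocks}. The root block is \emph{active}. A child of an active block of level $k<j$ is active if its number is $a_k$ modulo $p_k$.

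Let $Q$ be a ray of $K$ with foot $t$. The graph $H_\pi$ is obtained from $H[K^\circ]$ as follows.
\begin{enumerate}
\item Delete each vertex that belongs to an active block of level less than $j$ but to none of that block's children.
\item Star each active block of level $j$ with index $i$. If the bit is set and one of these blocks contains $t$, delete its star.
\item Delete the vertices of $Q$. Each edge with exactly one end on $Q$ is kept, and ends in a new flat vertex of degree one, called an \emph{exit}.
\end{enumerate}
The ray and its stem form a slit in $\Delta$. We order the exits by walking from $t$ up one side of the slit and down the other. In each component of $H_\pi$ that has exits, we compute shortest path trees from its first and from its last exit. For each flat vertex $u$ and each of the two trees, we follow the tree from $u$ to its root. If $s_A$ is the first star on this path and is reached after length $\delta$, then $(s_A,\delta)$ is a \emph{candidate} of $u$ of type $(j,i)$.

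\paragraph{Pieces.} Each edge with exactly one end on $Q$ meets the slit from the left or from the right. Edges at the tip of the slit count as left. For a type $(j,i)$ and a side $\sigma$, the \emph{half} $\Gamma(j,i,\sigma)$ is obtained from $H[K^\circ]$ in three steps. We star all blocks of level $j$ with index $i$. We delete the remaining vortex vertices. Finally, we delete all edges incident to $Q$ except the edges of $Q$ and those that meet it from side $\sigma$.

A half is planar, since each star can be placed outside $\Delta$ next to its block. The path $Q\cap K$ (see Claim~\ref{clm:tree}(c)) runs along one of its faces. Hence identifying two disjoint halves along $Q\cap K$ gives a planar graph, which we call a \emph{piece}. The map $\varphi$ sends each copy of a flat vertex to its original.

\begin{mdframed}
\textbf{Procedure} \textsc{Build}$(K)$ \hfill (initially called on the root)
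\begin{enumerate}
\item Call \textsc{Build} on the children of $K$.
\item Register each vertex of $K\setminus K^\circ$ in $H[K]$.
\item Let $Q_1,\dots,Q_r$ be the rays of $K$. For $Q=Q_r,\dots,Q_1$:
\begin{enumerate}
\item Using the current sketch, compute $\lambda(x,z)$ for each vortex vertex $x\in K^\circ$ and each hub $z$ of each block to which $x$ belongs.
\item For each plan, compute the candidates.
\item For each ordered pair of halves, add their piece to the sketch and preprocess it by Theorem~\ref{thm:planar}. In each of its two halves, give each flat $u\in K$ the anchor $(u,0)$, and as further anchors the candidates of $u$ that have the type of this half.
\end{enumerate}
\end{enumerate}
\end{mdframed}

\paragraph{Query.} To evaluate $\est(u,v)$, we try all pairs of anchors of $u$ and $v$ that lie in the same piece or are the same registered vertex. Step 3(a) evaluates estimates in the same way.

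\section{Analysis}\label{sec:analysis}

\begin{theorem}\label{thm:vortex}
Under the assumptions of Section~\ref{sec:prelim}, the construction takes $n^{1+o(1)}$ time. It produces a sketch of size $n^{1+o(1)}$, with $n^{o(1)}$ anchors per vertex, that is exact for all pairs of flat vertices.
\end{theorem}

\paragraph{Correctness.} Since $\lambda\ge d$, every edge and every anchor that we create is at least as long as the corresponding distance in $H$. So we have a sketch at all times, and only exactness is at issue. We first collect the properties of the separator tree.

\begin{claim}\label{clm:tree}
Let $K$ be a node.
\begin{enumerate}
\item[(a)] No edge joins the two children of $K$. If $K$ is a leaf, then $K=S(K)$.
\item[(b)] If $x\in K^\circ$ is a vortex vertex, then $\hat x\in K\setminus S(K)$.
\item[(c)] For each ray $Q$, the intersection $Q\cap K$ is empty or a subpath of $Q$.
\item[(d)] Each geodesic has $O(\log n)$ maximal subpaths inside $K$.
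\end{enumerate}
\end{claim}
\begin{proof}
The first part of (a) follows from Claim~\ref{clm:cut} if the curve is a crosscut, and from the Jordan curve theorem otherwise.

The vertex $\hat x$ is a leaf of $T$. So the only ray that contains it consists of $\hat x$ alone, and the foot of this ray lies in $I(x)$. Hence, if $x$ is in no bag of a node, then $\hat x$ is on none of its rays, and $x$ and $\hat x$ go to the same child. By induction, $x\in K$ implies $\hat x\in K$, and (b) follows. Also by induction, all faces incident to a flat vertex of $K$ are faces of the node $K$. At a leaf, each flat vertex of $K$ is therefore a corner and lies in $S(K)$. By (b), each vortex vertex of $K$ does too. This completes (a).

Two rays that meet continue together. So the vertices of $Q$ on rays of proper ancestors of $K$ form a suffix of $Q$, which is disjoint from $K$. The rest of $Q$ avoids the separators of these ancestors. By (a), it lies inside $K$ or is disjoint from $K$. This proves (c).

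For (d), each maximal subpath in $K$ other than the first is preceded by a vertex $y\notin K$. By (a), $y$ lies in a bag or on a ray of a proper ancestor. These bags contain $O(w\log n)$ vertices in total. There are $O(\log n)$ such rays, and they are disjoint from $K$. By Claim~\ref{clm:meet}, the geodesic leaves each of them at most once.
\end{proof}

The next lemma contains the induction on the width of the vortex. Let $C_0=1$ and $C_j=(4C_{j-1}+6)^2$.

\begin{lemma}\label{lem:hubs}
A geodesic that lies in $H'$ and avoids \textsc{Hubs}$(H',F,w)$ visits fewer than $C_w$ cells.
\end{lemma}
\begin{proof}
Call a foot of a long flight of a path a \emph{landing} of that path. A path that visits more than one cell has a landing in each cell it visits. It therefore suffices to prove the following for all $H'$, by induction on $j$:
\begin{quote}
No geodesic $P\subseteq H'$ that avoids \textsc{Hubs}$(H',F,j)$ has $C_j$ landings $t$ in distinct cells, each with $|B(t)\cap V(H')|\le j$.
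\end{quote}
For $j=0$ this holds because the bag of a landing contains a vertex of $P$.

Let $j\ge1$ and $c=C_{j-1}$, and suppose that $P$ is a counterexample. Number the cells in their order around the circle. By the Erd\H{o}s--Szekeres theorem, there are $4c+6$ of the given landings, $t_1,\dots,t_{4c+6}$ in the order of $P$, whose cell numbers are monotone. Let $U$ and $U'$ be the cells of $t_{c+1}$ and $t_{3c+6}$, and let $Q$ be the path that \textsc{Hubs} computes for this pair of cells.

The region between the two outermost flights of $Q$ that join two given cells is called a \emph{band}. (It is a single flight if the two coincide.) A band meets the circle only within its two cells. Claim~\ref{clm:cut} gives:
\begin{equation}\label{eq:band}
\parbox{0.85\textwidth}{If a subpath of $P$ contains no flat vertex of an outermost flight of $Q$, then it stays on one side of each outermost flight. If it lies inside a band, it visits at most two cells.}
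\end{equation}

\emph{Step 1: a long subpath of $P$ avoids $Q$.} By Claim~\ref{clm:meet}, $P_0=P\cap Q$ is empty or a common subpath. We claim that $P_0$ visits at most two cells. Its portion between its first and last vortex vertices consists of whole flights of $Q$ and edges between vortex vertices. None of these flights is outermost, because the ends of an outermost flight are hubs. If none of them is long, only one cell is visited. Otherwise the portion lies inside a band, and \eqref{eq:band} applies.

Call $t_k$ \emph{bad} if its flight meets $P_0$. At most two of the $t_k$ have the vortex vertex of their stem on $P_0$. Any other bad landing is on the stem that leaves the last vortex vertex before $P_0$, or on the stem that enters the first vortex vertex after $P_0$. So there are at most four bad landings, and they are consecutive. The index windows $[1,2c+1]$ and $[2c+6,4c+6]$ have four indices between them. Hence one of the two windows consists of landings of a single subpath $P'$ of $P$ that is disjoint from $Q$.

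The middle landing of this window lies in $U$ or $U'$. Of the others, $c$ lie in one component of $\partial\Delta\setminus(U\cup U')$ and $c$ lie in the other. We call these two sets the \emph{groups}.

\emph{Step 2: no flight of $Q$ separates two landings of $P'$.} Let $f$ be a flight of $Q$. If $f$ is not long, then one side of $f$ meets the circle only within one cell. A long flight of $P'$ is disjoint from $f$, so it lies on the other side. If $f$ is long, it lies in a band. Since $P'$ visits at least three cells, \eqref{eq:band} shows that $P'$ lies in one of the two regions outside this band. So it lies on one side of $f$.

\emph{Step 3: $Q$ meets all bags of one group.} Otherwise, choose $t$ in one group and $t'$ in the other such that $Q$ avoids $B(t)\cup B(t')$. The flights of $Q$ are disjoint crosscuts, and none separates $t$ from $t'$. So some crosscut from $t$ to $t'$ avoids all of them. Since $Q$ starts and ends at vortex vertices, this crosscut avoids the whole drawing of $Q$. But it separates $U$ from $U'$, which contradicts Claim~\ref{clm:cut} for the vortex graph $Q$.

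Thus $P'$ is a geodesic in $H'-V(Q)$ with $c$ landings in distinct cells, and each of their bags contains at most $j-1$ vertices of $H'-V(Q)$. It avoids \textsc{Hubs}$(H'-V(Q),F,j-1)$, contradicting the induction hypothesis.
\end{proof}

The hubs of a block are computed inside its node. They nevertheless work for geodesics that leave the node.

\begin{lemma}\label{lem:blocks}
There is a number $\Lambda=O(\log n)$ with the following property. If a geodesic $P$ avoids the hubs of a block $A$, then each vertex of $P$ that belongs to $A$ belongs to a child of $A$, and at most $\Lambda$ children occur in this way.
\end{lemma}
\begin{proof}
Let $K$ be the node of $A$. A vertex that belongs to $A$ but to no child lies in $X_K$, so it is a hub. By Claim~\ref{clm:tree}(d), $P$ has $O(\log n)$ maximal subpaths in $K$. Each lies in $H[K\setminus X_K]$ and, by Lemma~\ref{lem:hubs}, visits fewer than $C_w$ components of $\partial\Delta\setminus F_K$. Each such component contains at most two children of $A$.
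\end{proof}

We now show that every vertex finds the star it needs. Fix a node $K$ and a ray $Q$ of $K$ with foot $t$, and consider the corresponding iteration of Step 3 of \textsc{Build}$(K)$.

\begin{lemma}\label{lem:anchor}
Let $P$ be a geodesic in $H[K^\circ]$ from a flat vertex $u$ to a vertex $q$ of $Q$, with no other vertex on $Q$. Suppose that $\lambda(x,z)=d(x,z)$ whenever $x,z$ lie on $P$ and this value is computed. Then in some half $\Gamma$, the vertex $u$ receives an anchor $(a,\delta)$ with $\delta+d_\Gamma(a,q)\le d(u,q)$.
\end{lemma}
\begin{proof}
If $u=q$, the anchor $(u,0)$ suffices. Otherwise, let $\sigma$ be the side from which $P$ meets $Q$. If $P$ has no vortex vertex, then every half with side $\sigma$ contains $P$, and again $(u,0)$ suffices. So let $x$ be the last vortex vertex of $P$, and let $c$ be the foot of the stem on which $P$ leaves $x$.

\emph{Step 1: choosing the plan.} Let $A_0\supseteq A_1\supseteq\cdots$ be the blocks to which $x$ belongs, and let $x_k$ be the first vertex of $P$ that belongs to $A_k$. Let $j$ be the least level such that $P[x_j,x]$ contains a hub of $A_j$. Such a level exists by Lemma~\ref{lem:blocks}, because $x$ belongs to no child of its last block. Write $A=A_j$, and let $z$ be such a hub, say the $i$th.

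For $k<j$, all vertices of $P$ that belong to $A_k$ lie on $P[x_k,x]$. By Lemma~\ref{lem:blocks}, they all belong to children of $A_k$. At most $\Lambda$ children occur, and one of them is $A_{k+1}$. The number of any other child differs from that of $A_{k+1}$ by less than $2^{b+2}$, so the difference has at most $b+2$ prime factors. Hence one of the permitted primes divides none of these differences. Let $p_k$ be this prime, and let $a_k$ be the residue of the number of $A_{k+1}$. Set the bit if and only if $t\notin A$.

This defines a plan $\pi$ of type $(j,i)$. By induction on $k\le j$, the block $A_k$ is active, and no vertex of $P$ belongs to any other active block of level $k$. Consequently, all vortex vertices of $P$ that do not belong to $A$ are present in $H_\pi$.

\emph{Step 2: the image of $P$ in $H_\pi$.} Suppose that the interval of a vortex vertex $y$ meets $A$ but $y$ does not belong to $A$. Let $k<j$ be the largest level such that $y$ belongs to $A_k$. The interval of $y$ meets $A_{k+1}$ without being contained in it, so $y$ belongs to no child of $A_k$. Therefore:
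\begin{equation}\label{eq:pinch}
\text{Every vortex vertex whose interval meets $A$ is deleted or replaced by $s_A$.}
\end{equation}
The predecessor $p$ of $x_j$ on $P$ is neither deleted nor replaced, so it is flat. Let $L$ be the part of $P$ after $x$, where $q$ is replaced by the exit $e$ of the last edge of $P$. Then $P[u,p]$, followed by $s_A$ and then by $L$, is a path $P^*$ in $H_\pi$. The hub $z$ lies on $P[x_j,x]$, and $\lambda(x_j,z)$ and $\lambda(x,z)$ are exact. Hence, with $\varphi(e)=q$,
\begin{equation}\label{eq:tight}
P^*[u,y]\text{ has length }d(u,\varphi(y))\text{ for each }y\in Y:=V(L)\cup\{s_A\}.
\end{equation}

\emph{Step 3: one of the two tree paths from $u$ meets $Y$.} View $H_\pi$ as a vortex graph in which each star has its block as its interval. Let $\gamma$ be the crosscut that follows $P$ from $c$ to $q$, and then follows the slit to $t$. It meets the drawing of $H_\pi$ only in $L$ and in edges incident to $L$. By \eqref{eq:pinch}, the bag of $c$ in $H_\pi$ is $\{s_A\}$. The bag of $t$ contains no vertex of $K^\circ$, and by the choice of the bit it contains no star other than $s_A$. So, by Claim~\ref{clm:cut}, every path of $H_\pi$ between the two sides of $\gamma$ meets $Y$.

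The exits before $e$ lie on one side of $\gamma$, and the exits after $e$ lie on the other. The component of $u$ contains $e$. So either its first or its last exit equals $e$, or these two exits lie on different sides of $\gamma$. In both cases, one of the two tree paths from $u$ contains a vertex $y\in Y$. Call this path $W$.

\emph{Step 4: the first star on $W$ is $s_A$.} Since $W$ is a shortest path of $H_\pi$, by \eqref{eq:tight} the length of $W[u,y]$ is at most $d(u,\varphi(y))$. Replace each star edge of $W[u,y]$ by the stem it came from, together with the geodesic between the vortex vertex of that stem and the hub. This does not increase the length, and yields a walk in $H$ from $u$ to $\varphi(y)$. Weights are positive and shortest paths are unique, so this walk is $P[u,\varphi(y)]$, and no replacement decreased the length.

Each star on $W[u,y]$ therefore comes from an active block of level $j$ to which a vertex of $P$ belongs, so it is $s_A$. Moreover, $W[u,y]$ does contain a star, because $P[u,\varphi(y)]$ contains $x_j$, which is not a vertex of $H_\pi$. It follows that $(s_A,d(u,z))$ is a candidate of $u$ of type $(j,i)$. In $\Gamma(j,i,\sigma)$, the path from $s_A$ along $L$ reaches $q$ after length $d(z,q)$. As $z$ lies on $P$, the lemma follows.
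\end{proof}

\begin{lemma}\label{lem:exact}
After \textsc{Build}$(K)$, the sketch is exact for all pairs of flat vertices whose geodesic lies in $K$.
\end{lemma}
\begin{proof}
We use induction from the leaves up. By Claim~\ref{clm:tree}(a), a geodesic in $K$ that avoids all rays of $K$ contains a vertex of $K\setminus K^\circ$ or lies in a child. After Step 2, the sketch is exact for such geodesics. We show for $m=r,\dots,1$ that, after the iteration for $Q_m$, it is exact for each geodesic $P$ in $K$ that joins flat vertices $u,v$ and avoids $Q_1,\dots,Q_{m-1}$.

We may assume that $P$ lies in $K^\circ$ and meets $Q_m$, since otherwise it was covered earlier. By Claim~\ref{clm:meet}, $P\cap Q_m$ is a subpath $P[q,q']$. Let $x\ne z$ be vortex vertices of $P[u,q]$. The geodesic from $\hat x$ to $\hat z$ is $P[x,z]$ extended by two edges. By Claim~\ref{clm:tree}(b), it lies in $K$ and avoids $Q_1,\dots,Q_m$. So the sketch is exact for $\hat x,\hat z$ at the start of the iteration, and $\lambda(x,z)=d(x,z)$.

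Lemma~\ref{lem:anchor} thus applies to $P[u,q]$, and likewise to $P[v,q']$. It provides two halves and an anchor in each. In the piece formed by these halves, the two routes are joined by $Q_m[q,q']$. Hence
\[
\est(u,v)\le d(u,q)+d(q,q')+d(q',v)=d(u,v).\qedhere
\]
\end{proof}

\paragraph{Bounding Time and Space.} The following lemma, together with Lemma~\ref{lem:exact} for the root, proves Theorem~\ref{thm:vortex}.

\begin{lemma}
There is a number $N=2^{O(\sqrt{\log n}\log\log n)}$ such that the sketch has size at most $nN$ and each vertex has at most $N$ anchors. The construction takes $n^{1+o(1)}$ time.
\end{lemma}
\begin{proof}
Nodes of equal depth are disjoint, so $\sum_K|H[K]|=O(n\log n)$. The separator tree is built in $\tilde O(n)$ time: membership in a ray or a bag is an ancestor or interval test, and the side of a vertex is read off a face incident to it (to $\hat x$, for a vortex vertex $x$).

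A call \textsc{Hubs}$(H',F,w)$ performs $O(|F|^{2w})$ SSSP computations, and each adds $O(|F|^2)$ hubs. So each block has $2^{O(b)}$ hubs, and all hubs are found in time $2^{O(b)}\tilde O(n)$.

There are $2^{O(b)}$ types, and hence $2^{O(b)}$ pieces for each ray of $K$, each of size $O(|H[K]|)$. The permitted primes are polylogarithmic in $n$, so the number of plans is $2^{O(b)}(\log n)^{O(\sqrt{\log n})}$. Each plan takes $\tilde O(|H[K]|)$ time and gives each vertex at most two candidates. Each vertex lies in $O(\log n)$ nodes. This proves the bounds on the size and on the anchors.

These bounds do not depend on the values $\lambda$, so they hold throughout the construction. By Theorem~\ref{thm:planar}, preprocessing all pieces takes $n^{1+o(1)}$ time, and evaluating one estimate takes $N^2\log^{2+o(1)}n=n^{o(1)}$ time. Step 3(a) evaluates $2^{O(b)}|K|$ estimates for each ray of $K$, which takes $n^{1+o(1)}$ time in total.
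\end{proof}

\appendix
\section{Satisfying the input assumptions}\label{app}

Here $n$ is the number of vertices of the $K_h$-minor-free input $G$, so $|G|=O(n)$. Call a sketch of a graph of size $m=O(n)$ \emph{good} if it is exact for all pairs, has $n^{o(1)}$ anchors per vertex, and is computed in $m\,n^{o(1)}$ time. We obtain good sketches for three classes of increasing generality. A good sketch of $G$, preprocessed by Theorem~\ref{thm:planar}, proves Theorem~\ref{thm:main}.

\paragraph{Arbitrary vortex graphs.} We treat each component separately. A component without vortex vertices is planar and is its own sketch. In any other component, we attach to each vortex vertex $x$ a new flat vertex $\hat x$ by a short stem of weight zero. (Intervals can be widened slightly to make room, without increasing the width.)

Next we replace each weight $\ell(e)$ by $M\ell(e)+\rho(e)$. The $\rho(e)$ are independent and uniform in $\{1,\dots,n^c\}$ for a large constant $c$, and $M$ exceeds their sum. By the isolation lemma \cite{MVV}, all shortest paths are unique with probability $1-O(n^{3-c})$. This is the only use of randomness, and we take a union bound over the $O(n)$ vortex graphs that arise below.

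We apply Theorem~\ref{thm:vortex}, and then divide all edge weights and anchor values of the sketch by $M$, rounding down. Each rounded value is still at least the corresponding original distance. A sum of rounded values is at most the rounded sum, so exactness is preserved. Finally, $x$ inherits the anchors of $\hat x$, and every vertex mapped to $\hat x$ by $\varphi$ is mapped to $x$.

\paragraph{Almost-embeddable graphs.} A graph is \emph{$k$-almost-embeddable} if, after at most $k$ \emph{apices} are deleted, it is the union of a graph $G_0$ embedded in a surface of Euler genus at most $k$ and at most $k$ disjoint \emph{vortices}. The vortices are assigned disjoint discs whose interiors avoid $G_0$. A vortex meets $G_0$ in the vertices $p_1,\dots,p_r$ that lie, in this order, on the boundary of its disc. It has a path decomposition $X_1,\dots,X_r$ with $p_i\in X_i$ and $|X_i|\le k$.

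Let $G'$ be a weighted subgraph of such a graph. We register its apices and delete them. We remove the interiors of the discs, and split each $p_i$ into a flat vertex and a vortex vertex joined by a stem of weight zero. The path decompositions give each vortex vertex an interval of its boundary circle. The result satisfies the definition of a vortex graph of width $k$, except that $\Delta$ is replaced by a surface with boundary.

Consider one component $J$. If it has no flat vertex, it is already a vortex graph. If it has no vortex vertex, we cut a small hole and attach one by a stem of weight zero. Let $T$ be a shortest path tree of $J$ from a vortex vertex, and define rays as in Section~\ref{sec:ds}. Collapsing each boundary circle used by $J$ to a vertex gives a connected embedded graph. We pass to the surface defined by its rotation system, in which the embedding is cellular and the genus is no larger.

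The parent edges of the flat vertices form a spanning forest with one tree for each circle. We extend it to a spanning tree, and take a spanning tree of the dual among the remaining edges. Let $X$ consist of the edges used in the extension and the edges in neither tree. By Euler's formula, $|X|=O(k)$. Cutting the surface along the forest and $X$ leaves a disc \cite{Eppstein}, and this stays true if pendant branches of the forest are not cut. So, with the circles restored, cutting along $X$ and along the rays of the flat ends of $X$, including their stems, leaves a closed disc $D$.

We register in $J$, and then delete, the following $O(1)$ vertices:
\begin{itemize}
\item the flat ends of the edges of $X$;
\item the vertices at which two of the cut rays merge;
\item the vertices in the bags at the feet of the cut stems.
\end{itemize}
The cut rays fall into $s=O(1)$ disjoint paths, which we call \emph{seams}. Each seam is a shortest path of $J$ and appears twice on $\partial D$. The interval of each remaining vortex vertex is uncut and lies on $\partial D$.

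Start with one copy of $D$ and repeat the following $s$ times: to each side of a seam that is still unglued, glue a fresh copy of $D$ along the opposite side of the same seam. Gluing two discs along a boundary arc gives a disc. So the result is a vortex graph $H$ of width $k$ that consists of $O(1)$ copies of $D$. It projects to $J$ with edge weights preserved. We compute a good sketch of $H$, compose $\varphi$ with the projection, and give each vertex of $J$ the anchors of all its copies.

To see that this is exact for $u,v$, choose a shortest path $P$ between them with the fewest edges outside $T$. We may assume that it avoids the registered vertices. If $P$ contains two vertices of a seam, then it follows the seam between them, since otherwise rerouting along the seam would save an edge outside $T$. So $P$ crosses each seam at most once. Starting in the first copy of $D$, it therefore lifts to a path of the same length in $H$.

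\paragraph{Minor-free graphs.} The \emph{torso} of a node of a tree decomposition is the graph induced by its part, with the intersection with each adjacent part completed to a clique.

\begin{theorem}[\cite{RS,HJ}]
For each $h$ there is a $k$ such that, given an $n$-vertex $K_h$-minor-free graph, one can compute in $n^{1+o(1)}$ time a tree decomposition in which adjacent parts share at most $k$ vertices and all torsos are $k$-almost-embeddable. The output has size $O(n)$ and includes the apices, the embeddings and the path decompositions of the vortices.
\end{theorem}

We process the decomposition by centroids. A subproblem is a subtree $\tau$. Its graph $G_\tau$ is induced by the vertices that occur in parts of $\tau$ and not in the part of an earlier centroid. Let $V_0$ be the set of vertices of $G_\tau$ in the part of the centroid of $\tau$. For each component $\tau_i$ left by removing the centroid, let $G_i$ be the subgraph of $G_\tau$ induced by the parts of $\tau_i$, and let $Y_i=V(G_i)\cap V_0$. Then $|Y_i|\le k$, and we run SSSP in $G_i$ from each vertex of $Y_i$.

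Let $G'$ be $G[V_0]$ together with an edge $yy'$ of weight $d_{G_i}(y,y')$ for all $i$ and all distinct $y,y'\in Y_i$ at finite distance in $G_i$. Among parallel edges we keep the lightest. Then $G'$ is a subgraph of the torso of the centroid, and its distances are those of $G_\tau$ on $V_0$. We compute a good sketch of $G'$. For each $u\in V(G_i)\setminus V_0$, each $y\in Y_i$ and each anchor $(a,\delta)$ of $y$ in this sketch, we give $u$ the anchor $(a,\delta+d_{G_i}(u,y))$.

The result is a sketch of $G$. It is exact for each pair with a shortest path that lies in $G_\tau$ and meets $V_0$, as one sees by splitting the path at its first and last vertex in $V_0$. Every other path of $G_\tau$ lies in some $G_{\tau_i}$, and we recurse on the $\tau_i$. Each torso is processed once and each vertex takes part in $O(\log n)$ subproblems. The union of all these sketches is therefore a good sketch of $G$, which completes the proof of Theorem~\ref{thm:main}.

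\end{document}
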